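\documentclass{amsart}

\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\numberwithin{lemma}{section}
\numberwithin{equation}{section}

\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\one}{\mathbf 1}
\newcommand{\e}{\varepsilon}

\title[Quantum ergodicity for general billiards]
{Quantum ergodicity and its converse\\ for general billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that ergodic billiards are quantum ergodic, with no regularity imposed on the boundary beyond what is needed to define the billiard flow. This covers all bounded Lipschitz domains and all rectifiable Jordan domains, whereas earlier results required the boundary to have curvature. The main step is an Egorov theorem in Hilbert--Schmidt norm which holds in every open set of finite measure. Its error is measured by the phase space volume of the trajectories that cannot be continued. The same estimate shows that the converse fails: we construct a quantum ergodic planar domain all of whose sides are horizontal or vertical.
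\end{abstract}

\maketitle

\section{Introduction}

This paper concerns high frequency eigenfunctions in a nonempty open set $\Omega\subset\R^d$, $d\geq2$, of finite measure. We denote by $\Delta_\Omega$ the Dirichlet Laplacian. If $\Omega$ is a bounded Lipschitz domain, it may also be the Neumann Laplacian. Let $u_j$ be an orthonormal basis of eigenfunctions, $-\Delta_\Omega u_j=\lambda_j^2u_j$, extended by zero to $\R^d$. With $B_R:=\{\xi\in\R^d\colon|\xi|<R\}$, Weyl's law~\cite[\S\S3.2--3.3]{FLW} says that
\begin{equation}\label{e:weyl}
N(\lambda):=\#\{j\colon\lambda_j\leq\lambda\}=(2\pi)^{-d}|\Omega\times B_1|\,\lambda^d+o(\lambda^d).
\end{equation}

The classical system is the billiard flow, which we define without any assumption on $\partial\Omega$. A unit vector $\nu$ is an \emph{inner normal} at $y\in\partial\Omega$ if for each $\e>0$ there is $r>0$ such that
\begin{equation}\label{e:cone}
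\{x\colon (x-y)\cdot\nu>\e|x-y|,\ |x-y|<r\}\subset\Omega.
\end{equation}
A point $(x,\xi)\in\Omega\times\R^d$ moves with velocity $\xi$ until it reaches some $y\in\partial\Omega$. If exactly one inner normal at $y$ satisfies $\xi\cdot\nu<0$, the velocity changes to
$$
\mathcal R_\nu\xi:=\xi-2(\xi\cdot\nu)\nu
$$
and the motion continues. Otherwise the trajectory is \emph{lost}. It is also lost if its reflection times accumulate. Negative times are treated by reversing $\xi$. We write $\mathcal L(t)$ for the set of points lost between the times $0$ and $t$, and $\varphi_t$ for the time $t$ map on the complement of $\mathcal L(t)$. The billiard flow is \emph{complete} if every $\mathcal L(t)$ has measure zero. This is the case for all bounded Lipschitz domains and all rectifiable Jordan domains, see Lemma~\ref{l:complete}.

\subsection{Quantum ergodicity}

For a function $a(x,\xi)$ and $h>0$ put
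$$
\Op_h(a)u(x):=(2\pi h)^{-d}\int_{\R^{2d}}e^{i(x-y)\cdot\xi/h}a(x,\xi)u(y)\,dyd\xi.
$$
We extend $a\in C_c^\infty(\R^d\times\Sph^{d-1})$ to be homogeneous of degree $0$ in $\xi$. Then $A:=\Op_h(a)$ is bounded on $L^2(\R^d)$ and does not depend on $h$. Let $\langle a\rangle_\Omega$ be the mean of $a$ over $\Omega\times\Sph^{d-1}$. We call $\Omega$ \emph{quantum ergodic} if for every such $a$ and every choice of the basis $u_j$,
\begin{equation}\label{e:QE}
\frac1{N(\lambda)}\sum_{\lambda_j\leq\lambda}\big|\langle Au_j,u_j\rangle-\langle a\rangle_\Omega\big|^2\to0\quad\text{as }\lambda\to\infty.
\end{equation}
Equivalently, a density one subsequence of the $u_j$ equidistributes in position and direction. We begin with a consequence of our main estimate.

\begin{theorem}\label{t:QE}
If the billiard flow is complete and is ergodic on $\Omega\times\Sph^{d-1}$, then $\Omega$ is quantum ergodic. In particular, every bounded Lipschitz domain and every rectifiable Jordan domain with ergodic billiard flow is quantum ergodic.
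\end{theorem}

\noindent This was known for convex domains with $C^{1,1}$ boundary, by G\'erard--Leichtnam~\cite{GL}, and for piecewise smooth domains, by Zelditch--Zworski~\cite{ZZ}. Theorem~\ref{t:QE} implies, for instance, that a Baire generic convex planar domain is quantum ergodic (\S\ref{s:convex}). No arc of the boundary of such a domain is of class $C^{1,1}$.

The main estimate compares $\varphi_t$ with the Schr\"odinger group $U(t):=\exp(ith\Delta_\Omega/2)$, which we extend by zero to $L^2(\R^d)$. We put $a\circ\varphi_{-t}:=0$ wherever $\varphi_{-t}$ is undefined.

\begin{theorem}\label{t:egorov}
For every $\Omega$ as above, $t\in\R$, and $a\in L^2(\Omega\times\R^d)$,
\begin{equation}\label{e:egorov}
\lim_{h\to0}(2\pi h)^d\big\|U(t)\Op_h(a)U(-t)-\Op_h(a\circ\varphi_{-t})\big\|_{\HS}^2
=\int_{\mathcal L(t)}|a|^2\,dxd\xi.
\end{equation}
\end{theorem}

Our starting point is the method of Dyatlov--Galkowski~\cite{DG}. They count resonances, and estimate random waves, by bounding a Hilbert--Schmidt norm by the volume of a set of trajectories. Since only the volume enters, no structure is required of that set. We apply this principle to the trajectories along which a reflected wave cannot be constructed.

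For a rough boundary the usual parametrix is unavailable along \emph{every} reflected trajectory, and $\varphi_t$ may be nowhere continuous. We therefore use the principle at the scale of one wavelength. A bounded operator localized to frequencies $\mathcal O(1/h)$ carries a bounded flux through each boundary cell of size $h$, so any family of cells of small total area can be discarded. Near the remaining cells the domain is close to a half-space, and a parity argument shows that no tangential momentum is exchanged there. This gives the law of reflection for weak limits of symbols. Since $\varphi_t$ preserves volume, weak convergence then improves to convergence in norm.

The argument gives no rate in~\eqref{e:QE}. It also says nothing about the fate of lost trajectories, so it does not treat boundaries such as the Koch snowflake.

\subsection{The converse problem}

It is natural to ask whether quantum ergodicity implies classical ergodicity, see Zelditch~\cite{Ze10}. Gutkin~\cite{Gu} pointed out an obstruction: a billiard can have two ergodic components which are exchanged by time reversal, and real eigenfunctions cannot tell these apart. This leaves the question of whether a quantum ergodic billiard can have a nontrivial first integral which is even in $\xi$. We show that it can.

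\begin{theorem}\label{t:converse}
There exist pairwise disjoint closed squares $S_1,S_2,\ldots\subset(0,1)^2$, with sides parallel to the axes and finite total perimeter, accumulating only at the corner $(0,0)$, such that the domain
$$
\Omega=(0,1)^2\setminus\bigcup_kS_k
$$
with Dirichlet conditions is quantum ergodic.
\end{theorem}

\noindent The billiard flow in this domain is complete and preserves $\xi_1^2$ and $\xi_2^2$, so each trajectory takes at most four directions. By Theorem~\ref{t:egorov}, the quantum evolution respects these conservation laws for bounded times. Nevertheless almost all eigenfunctions equidistribute over all directions.

The squares are arranged in slanted rows. A sufficiently fine row acts on waves as a mirror, although it stops very few rays. At each high frequency some row still acts as a mirror and mixes the directions. We have no description of the part of a row which is in the process of becoming transparent, and we bound its effect by the volume of the trajectories that meet it. The construction needs infinitely many obstacles and does not address the converse problem on smooth compact manifolds.

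\subsection{Previous results}

On closed manifolds, quantum ergodicity is due to Shnirelman~\cite{Sh}, Zelditch~\cite{Ze87}, and Colin de Verdi\`ere~\cite{CdV}. Sunada~\cite{Su} and Zelditch~\cite{Ze96} showed that the converse holds if~\eqref{e:QE} is supplemented by a condition on off-diagonal matrix elements.

For domains, \cite{GL} derives a transport equation for semiclassical measures up to the boundary, and~\cite{ZZ} uses the parametrix for transversal reflections after removing a closed null set of singular trajectories. Boundary values of eigenfunctions in piecewise smooth domains were treated by Hassell--Zelditch~\cite{HZ} and Burq~\cite{Bu}. Burq--Dehman--Le Rousseau~\cite{BDL} propagate semiclassical measures for $C^1$ metrics and $C^2$ boundaries. All these arguments differentiate the normal vector. We know of no earlier version of Theorems~\ref{t:QE} and~\ref{t:egorov} for general $C^1$ domains or general convex domains.

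Two of our tools have been used for related purposes. Comparison with a half-space at almost every boundary point underlies the two-term asymptotics in Lipschitz domains of Brown~\cite{Br} for the heat trace and of Frank--Larson~\cite{FL} for Riesz means. These results do not involve the billiard flow. Mixed states with bounded phase space density were used by Figalli--Ligab\`o--Paul~\cite{FLP} to obtain the classical limit for rough potentials.

For rational polygons, Marklof--Rudnick~\cite{MR} deduced equidistribution in position, but not in direction, from the theorem of Kerckhoff--Masur--Smillie~\cite{KMS}. The proof of Theorem~\ref{t:converse} combines the latter theorem with screening by small obstacles, for which see Rauch--Taylor~\cite{RT}. Approximation by rational polygons with large denominators goes back to Zemlyakov--Katok~\cite{ZK} and~\cite{KMS}.

\subsection{Structure of the paper}

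\begin{itemize}
\item \S\ref{s:prelim} describes billiards in open sets and sets up a symbol calculus modulo errors that are small in Hilbert--Schmidt norm.
\item \S\ref{s:half} compares the domain with a half-space and estimates the flux through the boundary.
\item \S\ref{s:egorov} proves Theorem~\ref{t:egorov}.
\item \S\ref{s:QE} bounds the quantum variance and proves Theorem~\ref{t:QE}.
\item \S\ref{s:examples} treats generic convex domains and proves Theorem~\ref{t:converse}.
\end{itemize}

\section{Preliminaries}\label{s:prelim}

For Theorem~\ref{t:converse} we need to let part of the domain depend on $h$ in an arbitrary way. In \S\S\ref{s:prelim}--\ref{s:QE} we therefore work in one of the following settings, with $h$ tending to zero along a sequence.
\begin{itemize}
\item[(D)] $\Omega\subset\Omega_h\subset\Omega^+$ are open sets, $|\Omega^+|<\infty$, and $H$ is the Dirichlet realization of $-h^2\Delta$ on $\Omega_h$. A Borel set $F\subset\partial\Omega$, disjoint from all the $\Omega_h$, is fixed.
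\item[(N)] $\Omega_h=\Omega$ is a bounded Lipschitz domain, $H$ is the Neumann realization of $-h^2\Delta$, and $F=\partial\Omega$.
\end{itemize}
Theorems~\ref{t:QE} and~\ref{t:egorov} only use $\Omega_h=\Omega$ and $F=\partial\Omega$. Functions of $H$ are extended by zero to $L^2(\R^d)$, and we put
$$
U(t):=e^{-itH/(2h)},\qquad \Pi_R:=\one_{[0,R^2]}(H).
$$
By~\eqref{e:weyl} and domain monotonicity, $\rank\Pi_R=\mathcal O(h^{-d})$.

\subsection{Billiards in open sets}\label{s:billiards}

Let $\Gamma$ be a countably rectifiable hypersurface with unit normal $\nu$ and surface measure $dS$. For fixed $\xi$, the area formula for the map $(y,s)\mapsto x=y+s\xi$ reads
\begin{equation}\label{e:flux-measure}
dx=|\xi\cdot\nu(y)|\,dS(y)\,ds.
\end{equation}
In particular, almost every line is nowhere tangent to $\Gamma$, and it meets $\Gamma$ finitely often if $\Gamma$ has finite area. Also, almost every line avoids a given set of $\mathcal H^{d-1}$ measure zero.

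Let $W\subset\Omega$ be a bounded Lipschitz domain with inner normal $\nu_W$. We say that $y\in F\cap\partial W$ is \emph{good} if $\partial W$ is differentiable at $y$ and $F\cap\partial W$ has density one in $\partial W$ at $y$. By the theorems of Rademacher and Lebesgue, almost every point of $F\cap\partial W$ is good.

\begin{lemma}\label{l:patches}
1. There is a countable family $\mathcal W$ of bounded Lipschitz domains in $\Omega$ with the following property. If $\nu$ is an inner normal at $y\in\partial\Omega$ and $\xi\cdot\nu>0$, then some $W\in\mathcal W$ contains $y+s\xi$ for all small $s>0$.

\noindent 2. If $y\in F\cap\partial W$ is good, then $\nu_W(y)$ is an inner normal of $\Omega$, and the only other possible inner normal at $y$ is $-\nu_W(y)$.
\end{lemma}

\begin{proof}
1. Take $n\in\mathbb N$ and a ball $B\subset\Omega\cap\{|x|<n\}$ with rational center and radius. Let $W$ be the union of all open convex subsets of $\Omega\cap\{|x|<n\}$ which contain $B$. It is bounded and star-shaped with respect to a ball, hence Lipschitz~\cite[\S\S1.1.8--1.1.9]{Maz}. Each nonempty cone~\eqref{e:cone} is convex, so it lies in one of these domains. For small $\e$ the cone contains an initial part of the given ray.

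\noindent 2. The first claim follows from differentiability of $\partial W$. If $\nu\neq\pm\nu_W(y)$, then for small $\e$ the cones~\eqref{e:cone} contain a fixed proportion of $\partial W$ near $y$. They therefore meet $F$ and do not lie in $\Omega$.
\end{proof}

In case (N) we take $\mathcal W=\{\Omega\}$. By Lemma~\ref{l:patches}, almost every ray which is reflected at a point of $F$ arrives from inside some $W\in\mathcal W$, transversally and at a good point, and it is reflected by $\mathcal R_{\nu_W}$. This reflection preserves $|\xi\cdot\nu_W|\,d\xi$. Taking $F=\partial\Omega$ and using~\eqref{e:flux-measure} at each reflection, we see that up to null sets $\varphi_t$ is a measure preserving bijection from the complement of $\mathcal L(t)$ onto the complement of $\mathcal L(-t)$. For general $F$ we define
$$
\mathcal G(t):=\{(x,\xi)\in(\Omega\times\R^d)\setminus\mathcal L(t)\colon\text{all reflections between times $0$ and $t$ lie in }F\}.
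$$

A hyperplane $T$ through $y\in\partial\Omega$ is called \emph{tangent} if $\dist(z,T)=o(|z-y|)$ as $z\to y$ in $\partial\Omega$. The next lemma applies to bounded Lipschitz domains. It also applies to rectifiable Jordan curves, since the arc length parametrization is injective and has a nonzero derivative almost everywhere.

\begin{lemma}\label{l:complete}
If $\mathcal H^{d-1}(\partial\Omega)<\infty$ and $\partial\Omega$ has a tangent hyperplane at $\mathcal H^{d-1}$-almost every point, then the billiard flow is complete.
\end{lemma}

\begin{proof}
The set $\partial\Omega$ is countably rectifiable~\cite[Chapter~15]{Mat}. Thus almost every ray ends at a point with a tangent hyperplane, to which it is transversal. Let $\nu$ be the unit normal pointing to the side from which the ray arrives. For small $\e$ and $r=r(\e)$, the cone~\eqref{e:cone} is connected, misses $\partial\Omega$, and meets the ray. Hence it lies in $\Omega$, and $\nu$ is an inner normal. The required uniqueness holds almost everywhere by Lemma~\ref{l:patches}. Finally, by~\eqref{e:flux-measure} the number of reflections up to time $t$ has integral at most $C_R|t|\mathcal H^{d-1}(\partial\Omega)$ over $\Omega\times B_R$, so it is finite almost everywhere.
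\end{proof}

\subsection{Semiclassical analysis}

For operators on $L^2(\R^d)$ put
$$
\langle A,B\rangle_h:=(2\pi h)^d\tr(AB^*),\qquad \|A\|_h^2:=\langle A,A\rangle_h,
$$
and write $A\simeq B$ if $\|A-B\|_h\to0$. This relation is preserved by adjoints and by multiplication by uniformly bounded operators. By Plancherel's theorem, $\Op_h$ is a bijection from $L^2(\R^{2d})$ onto the Hilbert--Schmidt operators, and
\begin{equation}\label{e:isometry}
\|\Op_h(b)\|_h=\|b\|_{L^2}.
\end{equation}
Let $a$ lie in $C_c^\infty(\R^{2d})$ or be a homogeneous symbol as in~\eqref{e:QE}. Then
\begin{equation}\label{e:calculus}
\Op_h(b)^*\simeq\Op_h(\bar b),\qquad \Op_h(a)\Op_h(b)\simeq\Op_h(ab)\qquad\text{for all }b\in L^2(\R^{2d}).
\end{equation}
For $b\in C_c^\infty(\R^d\times(\R^d\setminus0))$ this is the usual calculus~\cite[Chapter~4]{Zw}. The general case follows by density from~\eqref{e:isometry}.

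\subsection{Spectral cutoffs}

Denote by $\one_R$ the indicator function of $\{|\xi|<R\}$, and put $D=-i\nabla$.

\begin{lemma}\label{l:cutoffs}
Let $a\in L^2(\Omega\times\R^d)$, $\chi\in C_c^\infty(\Omega)$, and let $q(\xi)$ be a polynomial. Then
\begin{gather}
\label{e:cut-1}
\Pi_R\Op_h(a)\simeq\Op_h(\one_Ra)\simeq\Op_h(a)\Pi_R,\\
\label{e:cut-2}
\chi q(hD)\Pi_R\simeq\Op_h(\chi q\one_R),\\
\label{e:cut-3}
\|\Pi_R-\Op_h(\one_{\Omega\times B_R})\|_h^2=(2\pi h)^d\rank\Pi_R-|\Omega\times B_R|+o(1).
\end{gather}
\end{lemma}

\begin{proof}
If $a\in C_c^\infty(\Omega\times\R^d)$ and $b=a/(1+|\xi|^2)$, then $\Op_h(b)$ maps into $C_c^\infty(\Omega)$ and $(1+H)\Op_h(b)\simeq\Op_h(a)$. Hence the relation
\begin{equation}\label{e:funcal}
g(H)\Op_h(a)\simeq\Op_h\big(g(|\xi|^2)a\big)\quad\text{for all }a\in L^2(\Omega\times\R^d)
\end{equation}
holds for $g(E)=(1+E)^{-1}$. The functions $g$ satisfying~\eqref{e:funcal} form a uniformly closed algebra, which therefore contains $C_c([0,\infty))$. If $a$ has compact support in $\{|\xi|<R\}$, or in $\{|\xi|>R\}$, choose $g$ supported on the same side of $R^2$ with $g(|\xi|^2)a=a$. This gives the first relation in~\eqref{e:cut-1} for such $a$, and then for all $a$ by density. The second one follows by taking adjoints.

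Next take a real $\kappa\in C_c^\infty(\Omega)$ equal to $1$ near $\supp\chi$, and $\theta\in C_c^\infty(\R^d)$ equal to $1$ on $B_1$. By interior elliptic regularity, each operator $(hD)^\alpha\kappa\Pi_R$ is bounded uniformly in $h$. Thus for $L>R$,
$$
\chi q(hD)\Pi_R-\chi q(hD)\theta(hD/L)\kappa\Pi_R
$$
has operator norm $\mathcal O(1/L)$. Its rank is $\mathcal O(h^{-d})$, so its norm $\|\cdot\|_h$ is also $\mathcal O(1/L)$. By~\eqref{e:calculus} and~\eqref{e:cut-1}, the second term is $\simeq\Op_h(\chi q\one_R)$. Letting $L\to\infty$ gives~\eqref{e:cut-2}.

Finally, for real $\chi$ we get from~\eqref{e:cut-2}
$$
\langle\Pi_R,\Op_h(\chi\one_R)\rangle_h=\langle\kappa\Pi_R,\Op_h(\chi\one_R)\rangle_h\to|B_R|\int\chi\,dx.
$$
Let $\chi\to\one_\Omega$ in $L^2$ and expand the square to obtain~\eqref{e:cut-3}.
\end{proof}

\section{Reduction to a half-space}\label{s:half}

Fix $R>0$ and $W\in\mathcal W$, and write $\nu=\nu_W$. Fix also an open set $X$ in which, after a rotation, $W$ is given by $x_d>\psi(x')$ with $\psi$ Lipschitz. For $u\in\Ran\Pi_R$ we have $\|H^ku\|\leq R^{2k}\|u\|$. Interior elliptic estimates at scale $h$ then give
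\begin{equation}\label{e:pointwise}
|(hD)^\alpha u(x)|\leq C_{\alpha,\delta}h^{-d/2}\|u\|\quad\text{if }\dist(x,\R^d\setminus\Omega)\geq\delta h.
\end{equation}

\begin{lemma}\label{l:blowup}
Let $y\in F\cap\partial W\cap X$ be good, and let $u_h\in\Ran\Pi_R$ with $\|u_h\|\leq1$. Along a subsequence,
$$
\tilde u_h(z):=h^{d/2}u_h(y+hz)
$$
converges in $C^\infty_{\mathrm{loc}}$ on the half-space $\mathbb H=\{z\cdot\nu(y)>0\}$ to the restriction of a function $u_\infty\in C^\infty(\R^d)$. This function is odd under $\mathcal R_{\nu(y)}$ in case (D) and even in case (N), and $\sup|\partial^\alpha u_\infty|$ is bounded in terms of $\alpha,R,d$ only.
\end{lemma}

\begin{proof}
Let $v_h^k$ be the rescaling of $H^ku_h$. On the rescaled domain $\widetilde\Omega_h$,
\begin{equation}\label{e:energy}
\|v_h^k\|_{L^2}\leq R^{2k},\qquad\|\nabla v_h^k\|_{L^2}\leq R^{2k+1}.
\end{equation}
The rescaled graph functions $\psi_h$ converge locally uniformly to the linear function $\psi_0$ whose graph is $\partial\mathbb H$. Every compact subset of $\mathbb H$ thus lies in $\widetilde\Omega_h$ for small $h$. By~\eqref{e:pointwise}, a subsequence of $\tilde u_h$ converges in $C^\infty_{\mathrm{loc}}(\mathbb H)$ to some $u$. The functions $v^k:=(-\Delta)^ku$ satisfy~\eqref{e:energy} on $\mathbb H$. We now determine their boundary conditions.

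In case (D), let $F_h\subset\R^{d-1}$ be the projection of the rescaling of $F\cap\partial W\cap X$. For $s>0$ and $v\in C_c^\infty(\widetilde\Omega_h)$, integration along vertical segments gives
$$
\int_{F_h}|v(z',\psi_h(z')+s)|^2\,dz'\leq s\|\nabla v\|_{L^2}^2.
$$
By density this holds for $v=v_h^k$. Since $y$ is good, $\one_{F_h}\to1$ in $L^1_{\mathrm{loc}}$. Therefore
$$
\int_{\R^{d-1}}|v^k(z',\psi_0(z')+s)|^2\,dz'\leq sR^{4k+2},
$$
and $v^k$ has zero trace on $\partial\mathbb H$.

In case (N), for $\phi\in C_c^\infty(\R^d)$ we have
$$
\int_{\widetilde\Omega_h}\nabla v_h^k\cdot\nabla\phi\,dz=\int_{\widetilde\Omega_h}v_h^{k+1}\phi\,dz.
$$
The part of $\widetilde\Omega_h\cap\supp\phi$ where $z\cdot\nu(y)\leq s$ has measure $\mathcal O(s)+o(1)$. By~\eqref{e:energy} we may let $h\to0$ and then $s\to0$. We get the same identity for $v^k$ on $\mathbb H$, which is the Neumann condition.

Let $u_\infty$ be the odd extension of $u$ in case (D) and the even extension in case (N). By the boundary conditions, $(-\Delta)^ku_\infty$ is the corresponding extension of $v^k$. Thus $\|\Delta^ku_\infty\|_{L^2(\R^d)}\leq\sqrt2R^{2k}$ for all $k$, and Sobolev embedding finishes the proof.
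\end{proof}

For a polynomial $q$, the current associated with the observable $q(hD)$ is
\begin{equation}\label{e:current}
J_q(u,v):=\frac h{2i}(\bar v\,\nabla w-w\,\nabla\bar v),\qquad w:=q(hD)u.
\end{equation}
We measure it on a copy of the graph raised by $\delta h$, where $0<\delta<1$:
$$
\beta_h(y):=\sup\big\{h^d|\nu(y)\cdot J_q(u,v)(y+\delta he_d)|\colon u,v\in\Ran\Pi_R,\ \|u\|,\|v\|\leq1\big\}.
$$
Let $\|q\|$ be the sum of the absolute values of the coefficients of $q$.

\begin{lemma}\label{l:flux}
For fixed $q$ and $\delta$, the functions $\beta_h$ are uniformly bounded on compact subsets of $\partial W\cap X$ as $h\to0$. At each good point $y$,
\begin{equation}\label{e:flux}
\limsup_{h\to0}\beta_h(y)\leq C\big(\|q-q\circ\mathcal R_{\nu(y)}\|+\delta\|q\|\big),
\end{equation}
where $C$ depends only on $R$, $d$, and the degree of $q$.
\end{lemma}

\begin{proof}
The first claim follows from~\eqref{e:pointwise}, since $W\subset\Omega$. For the second, take a subsequence and functions $u_h,v_h$ realizing the upper limit, and apply Lemma~\ref{l:blowup} to both. With $w_\infty=q(D)u_\infty$, the upper limit is the value at $\delta e_d$ of
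$$
\tfrac12\big|\bar v_\infty\,\partial_\nu w_\infty-w_\infty\,\partial_\nu\bar v_\infty\big|.
$$
Moving the point to $0$ changes this by at most $C\delta\|q\|$. Replacing $q$ by its even part under $\mathcal R_{\nu(y)}$ changes it by at most $C\|q-q\circ\mathcal R_{\nu(y)}\|$. After these changes $w_\infty$ and $v_\infty$ have the same parity. If both are odd, they vanish at $0$. If both are even, their normal derivatives vanish at $0$. In either case the expression is zero.
\end{proof}

\section{Proof of the Egorov theorem}\label{s:egorov}

\subsection{Transport in the interior}

Fix $b\in C_c^\infty(\Omega\times B_R)$ and put
$$
\gamma(t):=U(t)\Pi_R\Op_h(b)\Pi_RU(-t).
$$
The operator norm of $\gamma(t)$ and the norm $\|\gamma(t)\|_h$ are bounded uniformly in $t$ and $h$. By~\eqref{e:cut-1},
\begin{equation}\label{e:gamma}
\gamma(t)\simeq U(t)\Op_h(b)U(-t),\qquad\gamma(0)\simeq\Op_h(b).
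\end{equation}
Write $\gamma(t)=\sum_k\langle\cdot,g_k(t)\rangle e_k(t)$ as a finite sum, where $e_k(t),g_k(t)\in\Ran\Pi_R$ evolve by $U(t)$. Define smooth functions on $\R\times\Omega$ by
$$
\rho_q:=(2\pi h)^d\sum_k\big(q(hD)e_k\big)\bar g_k,\qquad j_q:=(2\pi h)^d\sum_kJ_q(e_k,g_k).
$$
The Schr\"odinger equation $\partial_tu=\frac{ih}2\Delta u$ and~\eqref{e:current} give
\begin{equation}\label{e:continuity}
\partial_t\rho_q+\Div j_q=0,\qquad j_q=\rho_{\xi q}-\frac h{2i}\nabla\rho_q.
\end{equation}

At a fixed point $x$, the sesquilinear forms $(q(hD)u)\bar v$ and $\nu\cdot J_q(u,v)$ on $\Ran\Pi_R$ have rank at most two. The trace of such a form against $\gamma(t)$ is at most twice the product of their operator norms. By~\eqref{e:pointwise} we obtain
\begin{gather}
\label{e:density-bound}
|\rho_q(t,x)|+|j_q(t,x)|\leq C_{q,\delta}\quad\text{if }\dist(x,\R^d\setminus\Omega)\geq\delta h,\\
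\label{e:current-bound}
|\nu(y)\cdot j_q(t,y+\delta he_d)|\leq C\beta_h(y),
\end{gather}
where in the last line $e_d$ is the coordinate vector from \S\ref{s:half}, and $C$ is independent of $q$ and $\delta$.

\begin{lemma}\label{l:interior}
Every sequence $h\to0$ has a subsequence along which
\begin{equation}\label{e:weak-limit}
\langle\gamma(t),\Op_h(a)\rangle_h\to\int f(t)\,\bar a\,dxd\xi\quad\text{for all }t\in\R,\ a\in L^2(\Omega\times\R^d).
\end{equation}
The function $f$ is bounded, weakly continuous in $t$, vanishes for $|\xi|>R$, and satisfies
\begin{equation}\label{e:transport}
(\partial_t+\xi\cdot\nabla_x)f=0,\qquad f(0)=b.
\end{equation}
Moreover, $\rho_q\to\int qf\,d\xi$ and $j_q\to\int\xi qf\,d\xi$ as distributions on $\R\times\Omega$.
\end{lemma}

\begin{proof}
Write $\gamma(t)=\Op_h(f_h(t))$. By~\eqref{e:isometry}, $f_h(t)$ is bounded in $L^2$. By~\eqref{e:cut-2} and~\eqref{e:calculus}, for $\chi\in C_c^\infty(\Omega)$ we have uniformly in $t$
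\begin{equation}\label{e:moments}
\int\chi\rho_q\,dx=(2\pi h)^d\tr\big(\chi q(hD)\Pi_R\gamma(t)\big)=\int\chi q\one_Rf_h(t)\,dxd\xi+o(1).
\end{equation}
By~\eqref{e:continuity}, the left-hand side has a uniformly bounded derivative in $t$. The functions $\chi q\one_R$ span a dense subspace of $L^2(\Omega\times B_R)$. On the rest of $\Omega\times\R^d$, $f_h(t)$ tends weakly to zero by~\eqref{e:cut-1}. The Arzel\`a--Ascoli theorem and a diagonal argument now give~\eqref{e:weak-limit} with a weakly continuous limit. The limits of $\rho_q$ and $j_q$, as well as~\eqref{e:transport}, follow from~\eqref{e:gamma}, \eqref{e:continuity}, and~\eqref{e:moments}.

For $a_1,a_2\in C_c^\infty(\Omega\times\R^d)$, the Cauchy--Schwarz inequality for traces gives
$$
|\langle\gamma(t),\Op_h(a_1)\Op_h(a_2)\rangle_h|\leq\|\gamma(t)\|_{L^2\to L^2}\|a_1\|_{L^2}\|a_2\|_{L^2}.
$$
In the limit, $|\int f(t)\overline{a_1a_2}|\leq C\|a_1\|_{L^2}\|a_2\|_{L^2}$. Hence $|f|\leq C$.
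\end{proof}

\subsection{The law of reflection}

By~\eqref{e:transport} and weak continuity, for all $t,s$ we have
\begin{equation}\label{e:free}
f(t+s,x+s\xi,\xi)=f(t,x,\xi)
\end{equation}
for almost every $(x,\xi)$ such that the segment from $x$ to $x+s\xi$ lies in $\Omega$. Thus $f$ is constant along almost every free flight. For $W\in\mathcal W$, this defines boundary values $f(t,y,\xi)$ from inside $W$ for almost every $(t,y,\xi)\in\R\times\partial W\times\R^d$.

\begin{lemma}\label{l:reflection}
For almost every $(t,y,\xi)\in\R\times(F\cap\partial W)\times\R^d$,
\begin{equation}\label{e:reflection}
f(t,y,\mathcal R_{\nu(y)}\xi)=f(t,y,\xi).
\end{equation}
Consequently, for each $t$ we have $f(t)\circ\varphi_t=b$ almost everywhere on $\mathcal G(t)$.
\end{lemma}

\begin{proof}
We work in the chart $X$ of \S\ref{s:half}. Put
$$
\Phi_q(t,y):=\int q(\xi)\,(\xi\cdot\nu(y))\,f(t,y,\xi)\,d\xi,
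$$
and take $\chi\in C_c^\infty(\R\times X)$. Integrating along free flights and using~\eqref{e:flux-measure}, we get
\begin{equation}\label{e:green}
\int_{\R\times W\times\R^d}(\partial_t\chi+\xi\cdot\nabla\chi)\,qf\,dtdxd\xi=-\int_{\R\times\partial W}\chi\,\Phi_q\,dtdS.
\end{equation}
On the other hand, let $W_h:=X\cap\{x_d>\psi(x')+\delta h\}$. By~\eqref{e:continuity} and the divergence theorem,
\begin{equation}\label{e:green-h}
\int_{\R\times W_h}(\rho_q\,\partial_t\chi+j_q\cdot\nabla\chi)\,dtdx
=-\int_{\R\times\partial W}\nu(y)\cdot(\chi j_q)(t,y+\delta he_d)\,dtdS(y).
\end{equation}
The integrand on the left is bounded uniformly in $h$ by~\eqref{e:density-bound}, so a thin neighborhood of $\partial W$ contributes little. By Lemma~\ref{l:interior}, the left-hand side of~\eqref{e:green-h} converges to that of~\eqref{e:green}. Using~\eqref{e:current-bound}, the uniform bound on $\beta_h$, and Fatou's lemma, we obtain
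$$
\Big|\int\chi\,\Phi_q\,dtdS\Big|\leq C\int|\chi|\,\limsup_{h\to0}\beta_h\,dtdS.
$$
Since $\chi$ is arbitrary, $|\Phi_q(t,y)|\leq C\limsup\beta_h(y)$ almost everywhere.

We restrict this inequality to the good points, apply~\eqref{e:flux}, and let $\delta\to0$ along a sequence. For almost every $(t,y)$ with $y\in F\cap\partial W\cap X$, this gives
\begin{equation}\label{e:Phi}
|\Phi_q(t,y)|\leq C\|q-q\circ\mathcal R_{\nu(y)}\|.
\end{equation}
The exceptional set can be taken to be the same for all $q$ with rational coefficients. The constant depends on $q$ only through its degree, so~\eqref{e:Phi} extends by continuity to all real polynomials.

Thus the compactly supported function $\xi\mapsto(\xi\cdot\nu(y))f(t,y,\xi)$ is orthogonal to every polynomial which is even under $\mathcal R_{\nu(y)}$. It is therefore odd, which proves~\eqref{e:reflection}.

For the last claim, recall that $\mathcal W$ is countable. By~\eqref{e:flux-measure} and preservation of measure, the initial points whose trajectories meet an exceptional triple $(t,y,\xi)$ form a null set. Along almost every trajectory starting in $\mathcal G(t)$, we can then apply~\eqref{e:free} and~\eqref{e:reflection} alternately, finitely many times.
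\end{proof}

\subsection{Proof of Theorem~\ref{t:egorov}}

\begin{lemma}\label{l:egorov}
If $a\in L^2(\Omega\times\R^d)$ vanishes outside $\mathcal G(t)$, then
$$
U(t)\Op_h(a)U(-t)\simeq\Op_h(a\circ\varphi_{-t}).
$$
\end{lemma}

\begin{proof}
Let $b\in C_c^\infty(\Omega\times\R^d)$ and take $R$ large. By~\eqref{e:gamma} and Lemmas~\ref{l:interior} and~\ref{l:reflection}, along a subsequence of any given sequence,
$$
\big\langle U(t)\Op_h(b)U(-t),\Op_h(a\circ\varphi_{-t})\big\rangle_h\to\int_{\mathcal G(t)}(f(t)\circ\varphi_t)\,\bar a=\int b\,\bar a.
$$
Hence the full sequence converges. By~\eqref{e:isometry} the same limit holds for all $b\in L^2(\Omega\times\R^d)$, in particular for $b=a$. The two operators in the statement then have norms $\|\cdot\|_h$ at most $\|a\|_{L^2}$, and their inner product tends to $\|a\|_{L^2}^2$. So their difference tends to zero.
\end{proof}

To prove Theorem~\ref{t:egorov}, take $\Omega_h=\Omega$ and $F=\partial\Omega$, and put $a'=a\one_{\mathcal L(t)}$. By Lemma~\ref{l:egorov} applied to $a-a'$, the operator in~\eqref{e:egorov} is $\simeq U(t)\Op_h(a')U(-t)$. This has the same Hilbert--Schmidt norm as $\Op_h(a')\one_\Omega$. Taking adjoints and using~\eqref{e:calculus}, we see that $\Op_h(a')\one_\Omega\simeq\Op_h(a')$. Now~\eqref{e:egorov} follows from~\eqref{e:isometry}.\qed

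\section{Proof of quantum ergodicity}\label{s:QE}

\subsection{Variance bound}

Let $\pi_E$ be the eigenprojections of $H$, and put $\mathbb D(B):=\sum_E\pi_EB\pi_E$. The map $\mathbb D$ does not increase the Hilbert--Schmidt norm, and $\mathbb D(U(t)BU(-t))=\mathbb D(B)$.

\begin{lemma}\label{l:variance}
Let $A=\Op_h(a)$ be as in~\eqref{e:QE}, $c\in\mathbb C$, and $T>0$. Put $b:=(a-c)\one_{\Omega\times B_1}$, $b':=b\one_{\mathcal G(T)}$, and
$$
\eta:=\limsup_{h\to0}\,(2\pi h)^d\rank\Pi_1-|\Omega\times B_1|.
$$
Then
\begin{equation}\label{e:variance}
\limsup_{h\to0}\big\|\mathbb D\big((A-c)\Pi_1\big)\big\|_h
\leq\Big\|\frac1T\int_0^Tb'\circ\varphi_{-t}\,dt\Big\|_{L^2}+\|b-b'\|_{L^2}+\|A-c\|\sqrt\eta.
\end{equation}
\end{lemma}

\begin{proof}
By~\eqref{e:cut-3}, replacing $\Pi_1$ by $\Op_h(\one_{\Omega\times B_1})$ costs at most the last term. By~\eqref{e:calculus}, $(A-c)\Op_h(\one_{\Omega\times B_1})\simeq\Op_h(b)$. By~\eqref{e:isometry}, replacing $b$ by $b'$ costs at most the second term. Finally,
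$$
\|\mathbb D(\Op_h(b'))\|_h\leq\Big\|\frac1T\int_0^TU(t)\Op_h(b')U(-t)\,dt\Big\|_h.
$$
The right-hand side converges to the first term by Lemma~\ref{l:egorov} and dominated convergence.
\end{proof}

\subsection{Proof of Theorem~\ref{t:QE}}

Apply Lemma~\ref{l:variance} with $\Omega_h=\Omega$, $F=\partial\Omega$, and $c=\langle a\rangle_\Omega$. We have $\eta=0$ by~\eqref{e:weyl}, and $b'=b$ almost everywhere by completeness. The flow is ergodic on each level set of $|\xi|$, and $b$ has mean zero there. By the mean ergodic theorem, the first term in~\eqref{e:variance} tends to zero as $T\to\infty$. Hence
$$
h^d\sum_{\lambda_j\leq1/h}|\langle(A-c)u_j,u_j\rangle|^2\leq h^d\big\|\mathbb D\big((A-c)\Pi_1\big)\big\|_{\HS}^2\to0.
$$
Together with~\eqref{e:weyl} this gives~\eqref{e:QE}. The last sentence of the theorem follows from Lemma~\ref{l:complete}.\qed

\section{Examples}\label{s:examples}

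From now on $d=2$. Fix symbols $a_m$, $m\geq1$, whose span is sequentially dense in $C_c^\infty(\R^2\times\Sph^1)$. We normalize them so that $|a_m|\leq1$ and $\|A_m\|\leq1$, where $A_m=\Op_h(a_m)$. For a domain $P$ with complete billiard flow put
$$
\sigma_P(T):=\sum_m2^{-m}\Big\|\frac1T\int_0^Ta_m\circ\varphi_{-t}\,dt-\langle a_m\rangle_P\Big\|^2_{L^2(P\times B_1)}.
$$
By the mean ergodic theorem, $\sigma_P(\infty):=\lim_{T\to\infty}\sigma_P(T)$ exists and equals $\inf_T\sigma_P(T)$. It vanishes exactly when the flow is ergodic.

\subsection{Rational polygons}

Let $P$ be a bounded connected polygon, possibly with holes and slits. Suppose that the linear parts of the reflections in its sides generate a finite group $G$. Then $P$ unfolds to a compact connected translation surface. The theorem of Kerckhoff--Masur--Smillie~\cite{KMS} states that on such a surface the flow in almost every direction is uniquely ergodic. So the billiard flow is ergodic on $P\times G\xi$ for almost every $\xi$.

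If $G$ contains the rotation by $2\pi/n$, then the mean of $a_m$ over $P\times G\xi$ differs from $\langle a_m\rangle_P$ by at most $\min(2,C\|a_m\|_{C^1}/n)$. Therefore
\begin{equation}\label{e:rational}
\sigma_P(\infty)\leq|P|\,\omega(n),\qquad\omega(n)\to0\quad\text{as }n\to\infty,
\end{equation}
with $\omega$ independent of $P$.

\subsection{Generic convex domains}\label{s:convex}

Bounded convex planar domains form a Baire space in the Hausdorff metric. For fixed $T$, the function $P\mapsto\sigma_P(T)$ is continuous. Indeed, almost every trajectory of $P$ has finitely many reflections up to time $T$, all of them transversal and at points with a unique supporting line. Such a trajectory is the limit of the trajectories with the same initial point in any sequence of convex domains converging to $P$.

Thus $\{P\colon\sigma_P(\infty)<\e\}$ is open, and by~\eqref{e:rational} it is dense. Intersecting these sets and applying Theorem~\ref{t:QE}, we conclude that \emph{a generic convex planar domain is quantum ergodic}, for both boundary conditions.

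A generic convex curve is $C^1$ and strictly convex, and its curvature vanishes almost everywhere~\cite{Kl,Za}. It therefore has no $C^{1,1}$ arc, and neither~\cite{GL} nor~\cite{ZZ} applies to it.

\subsection{Proof of Theorem~\ref{t:converse}}

Put $Q=(0,1)^2$ and $K_k=Q\cap\{|x|<2^{-k}\}$. By a \emph{table} we mean the complement in $Q$ of finitely many disjoint closed obstacles contained in $K_1$. Each obstacle is either a square with sides parallel to the axes, or a slit whose angle with the horizontal lies in $\pi\mathbb Q$. A table is connected and has area at least $1/2$. By~\eqref{e:rational} we can fix integers $n_k$ such that
\begin{equation}\label{e:n-k}
\sigma_P(\infty)<2^{-k}\quad\text{for every table $P$ having a slit at angle }\pi/n_k.
\end{equation}

For a nonempty open set $\Omega\subset Q$, let $\pi_\mu$ be the projection onto $\ker(-\Delta_\Omega-\mu^2)$, with Dirichlet conditions, and put
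$$
V_\Omega(\lambda):=\sum_m2^{-m}\lambda^{-2}\sum_{\mu\leq\lambda}\big\|\pi_\mu\big(A_m-\langle a_m\rangle_\Omega\big)\pi_\mu\big\|_{\HS}^2.
$$
The $m$-th term is $\mathcal O(2^{-m})$ uniformly, since $N(\lambda)\leq\lambda^2$ by comparison with $Q$. If $V_\Omega(\lambda)\to0$, then $\Omega$ is quantum ergodic. The following bound allows arbitrary changes to a table inside a set of small perimeter.

\begin{lemma}\label{l:blackbox}
There is an absolute constant $C_0$ with the following property. Let $P$ be a table, $T\geq1$, and $Z$ a finite union of closed squares of total perimeter $p\in(0,1]$. Then there exists $\Lambda$ such that
$$
V_{\Omega'}(\lambda)\leq C_0\big(\sigma_P(T)+Tp\big)
$$
for all $\lambda\geq\Lambda$ and all open sets $\Omega'$ with $P\setminus Z\subset\Omega'\subset P$.
\end{lemma}

\begin{proof}
It suffices to bound $\limsup V_{\Omega_h}(1/h)$ for an arbitrary sequence $h\to0$ and arbitrary such sets $\Omega_h$. We are in case (D) with $\Omega=P\setminus Z$, $\Omega^+=P$, and $F=\partial P\setminus Z$.

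Up to a null set, $\mathcal G(T)$ contains every point whose trajectory in $P$ avoids $Z$ during $[0,T]$. By~\eqref{e:flux-measure} and $|Z|\leq p^2/16$, the other points of $P\times B_1$ have volume at most $CTp$. By~\eqref{e:weyl} for $P$ and domain monotonicity, $\eta\leq\pi|Z|$. Also $|\langle a_m\rangle_{\Omega_h}-\langle a_m\rangle_P|\leq C|Z|$. Now apply Lemma~\ref{l:variance} with $c=\langle a_m\rangle_P$, square, and sum over $m$ with weights $2^{-m}$.
\end{proof}

We measure the distance between open subsets of $Q$ by
$$
\mathbf d(\Omega,\Omega'):=\|\Delta_\Omega^{-1}-\Delta_{\Omega'}^{-1}\|_{L^2(Q)\to L^2(Q)}+|\Omega\triangle\Omega'|.
$$
We need two facts about it. First, by Mosco's criterion (see~\cite{Da}), $\Delta_{\Omega^l}^{-1}\to\Delta_\Omega^{-1}$ in norm provided that:
\begin{itemize}
\item[(M1)] every element of $H_0^1(\Omega)$ is an $H^1$ limit of elements of $H_0^1(\Omega^l)$;
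\item[(M2)] every weak $H^1$ limit point of a sequence $u_l\in H_0^1(\Omega^l)$ lies in $H_0^1(\Omega)$.
\end{itemize}

Second, $V_\Omega(\lambda)$ is jointly upper semicontinuous in $\Omega$ and $\lambda>0$. Indeed, under a small perturbation each eigenvalue splits into a cluster whose total projection is close to the original one. Splitting the cluster into eigenspaces, or dropping some of them, can only decrease the sum defining $V$. Therefore
\begin{equation}\label{e:open}
\{\Omega\colon V_\Omega<\e\text{ on }[\Lambda,\Lambda']\}\quad\text{is open for all }0<\Lambda<\Lambda'<\infty.
\end{equation}

An \emph{$\e$-move} from a table $P$ is a sequence of tables $P^l$ with $\mathbf d(P^l,P)\to0$, together with a \emph{threshold} $\Lambda$ independent of $l$, such that $V_{P^l}<\e$ on $[\Lambda,\infty)$ for all $l$. To perform the move is to replace $P$ by some $P^l$. We first describe a sequence of moves, and afterwards say how $l$ is chosen in each.

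The moves are grouped in stages. At the start of stage $k$ the table has exactly one slit $I_k$, which lies in $K_k$ and has angle $\pi/n_k$. We begin with $Q\setminus I_1$. Each move of stage $k$ will be a $2C_02^{-k}$-move.

\smallskip
\noindent\emph{Step 1: adding a slit.} Let $P$ be the current table. By~\eqref{e:n-k}, choose $T\geq1$ with $\sigma_P(T)<2^{-k}$. Choose a square $Z\subset P\cap K_{k+1}$ of perimeter less than $2^{-k}/T$. Let $P^l$ be obtained from $P$ by removing a slit at angle $\pi/n_{k+1}$ which lies in $Z$ and shrinks to its center as $l\to\infty$.

Condition (M2) is trivial, and (M1) holds because a point has zero capacity in the plane. By Lemma~\ref{l:blackbox} this is a $2C_02^{-k}$-move. We perform it and call the new slit $I_{k+1}$.

\smallskip
\noindent\emph{Step 2: dissolving the old slit.} For $s\in[0,1]$, let $P_s$ be the current table with the initial fraction $s$ of $I_k$ erased. For $s=1$ the whole slit is erased. All these tables have the slit $I_{k+1}$, so $\sigma_{P_s}(\infty)<2^{-k}$.

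For fixed $T$, the trajectories of $P_s$ and $P_{s'}$ agree up to time $T$ outside a set of volume $\mathcal O(T|s-s'|)$ in $Q\times B_1$. Thus $\sigma_{P_s}(T)$ is continuous in $s$. By compactness there is $T_0$ such that
\begin{equation}\label{e:T-0}
\text{for each $s\in[0,1]$ there is $T\in[1,T_0]$ with }\sigma_{P_s}(T)<2^{-k}.
\end{equation}

Fix an integer $M>12\cdot2^kT_0$ and cut $I_k$ into consecutive segments $J_1,\dots,J_M$ of equal length. We replace them one at a time, in this order, by rows of squares. For the $i$-th replacement, divide $J_i$ into $l$ equal parts. At the midpoint of each part, center a square of side $|J_i|/(Ml)$ with sides parallel to the axes. For large $l$ these squares lie in $K_k$ and are disjoint from each other, from $J_{i+1}\cup\dots\cup J_M$, and from the other obstacles. Erasing $J_i$ and removing the squares thus gives a table $P^l$.

We check that $P^l$ converges to the table $P$ from before the replacement. Every compact subset of $P$ lies in $P^l$ for large $l$, which gives (M1). For (M2), let $u_l\in H_0^1(P^l)$ converge weakly to $u$ along a subsequence. The traces on $J_i$ converge in $L^2(J_i)$. The trace of $u_l$ vanishes on the part of $J_i$ covered by the squares. This part is periodic, and its indicator function converges weakly to a constant which is at least $1/M$. Hence $u$ has zero trace on $J_i$. It also vanishes on the other obstacles and on $\partial Q$, so $u\in H_0^1(P)$.

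Let $Z$ consist of the rows already placed on $J_1,\dots,J_{i-1}$, together with the square of side $2|J_i|$ centered at the midpoint of $J_i$. This set does not depend on $l$, and its total perimeter is at most $4/M+8/M$. Moreover,
$$
P_{i/M}\setminus Z\subset P^l\subset P_{i/M}.
$$
By Lemma~\ref{l:blackbox}, \eqref{e:T-0}, and the choice of $M$, the replacement is a $2C_02^{-k}$-move. After $M$ such moves the only slit left is $I_{k+1}$, and stage $k$ is over. The squares added in this stage lie in $K_k$ and have total perimeter $4|I_k|/M\leq2^{-k}$.

\smallskip
\noindent\emph{Step 3: choosing the parameters.} Number all the moves consecutively. Let the $j$-th one be an $\e_j$-move with threshold $\Lambda_j$, producing a table $\Omega_j$. Then $\e_j\to0$. Increasing the thresholds if necessary, we assume that $\Lambda_1\geq1$ and $\Lambda_{j+1}\geq\Lambda_j+1$.

Once $\Omega_j$ has been chosen, we can fix the next move and its threshold $\Lambda_{j+1}$ \emph{before} choosing $\Omega_{j+1}$. Since $V_{\Omega_j}<\e_j$ on $[\Lambda_j,\Lambda_{j+1}]$, by~\eqref{e:open} there is $r_j>0$ such that
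\begin{equation}\label{e:balls}
\mathbf d(\Omega',\Omega_j)\leq r_j\quad\Longrightarrow\quad V_{\Omega'}<\e_j\text{ on }[\Lambda_j,\Lambda_{j+1}].
\end{equation}
We perform the next move with $l$ so large that $\mathbf d(\Omega_{j+1},\Omega_i)<r_i$ for all $i\leq j$. This is possible by induction, because $P^l\to\Omega_j$.

Let $S_1,S_2,\dots$ be all the squares that have been added, and put $\Omega=Q\setminus\bigcup_kS_k$. These squares are disjoint, have finite total perimeter, and accumulate only at the origin. In particular $\Omega$ is open and connected.

During stage $k$ the tables $\Omega_j$ agree with $\Omega$ outside $K_k$. Every compact subset of $\Omega$ thus lies in $\Omega_j$ for large $j$, which gives (M1). If $u$ is a weak limit as in (M2), then $\chi u\in H_0^1(\Omega)$ for every smooth $\chi$ vanishing near the origin. Since a point has zero capacity, $u\in H_0^1(\Omega)$. Hence $\mathbf d(\Omega_j,\Omega)\to0$, and so $\mathbf d(\Omega,\Omega_j)\leq r_j$ for every $j$.

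By~\eqref{e:balls}, $V_\Omega<\e_j$ on $[\Lambda_j,\Lambda_{j+1}]$ for every $j$. These intervals cover $[\Lambda_1,\infty)$, so $V_\Omega(\lambda)\to0$ and $\Omega$ is quantum ergodic.\qed

\end{document}
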